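# Finite-time blow-up for the Plateau flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the half-harmonic map heat flow (Plateau flow) can blow up in finite time, answering a question of Struwe. Blow-up occurs, for an open set of data, for every closed connected surface of positive genus in $\mathbb R^3$. For surfaces with a rotationally symmetric waist, such as round tori, we find a stable regime in which one disc concentrates at the scale $C(T-t)e^{-2\sqrt{|\log(T-t)|}}$, and we compute $C$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\Lambda=(-\partial_x^2)^{1/2}$. Let $N\subset\mathbb R^n$ be a smooth closed hypersurface with nearest-point projection $\Pi$. The Plateau flow for $u(\cdot,t):\mathbb T\to N$ is
$$u_t=-\tau(u),\qquad \tau(u)=d\Pi(u)\Lambda u. \tag{1.1}$$
It is the $L^2$ gradient flow of $E(u)=\frac12\int u\cdot\Lambda u$, the Dirichlet energy of the harmonic extension of $u$ to the disc. Its nonconstant stationary points are free boundary minimal discs.

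### Previous results

Wettstein proved global regularity for small energy (see [We]). Struwe [S] treated arbitrary energy. We use the following part of [S, Theorem 1.1].

> For smooth data, (1.1) has a unique smooth solution on a maximal interval $[0,T)$. If $T<\infty$, then a fixed positive amount of the energy of the harmonic extension concentrates in arbitrarily small balls.

In particular, the solution continues as long as $\|u_x\|_{L^2}$ stays bounded. Wright [Wr] proved uniqueness of weak solutions, and [RSW] extends the flow to other domains.

After stating this theorem, Struwe asks for data that blow up in finite time, as in the example of Chang–Ding–Ye [CDY] for the harmonic map flow. Sire, Wei and Zheng [SWZ1] constructed *infinite-time* blow-up for maps $\mathbb R\to\mathbb S^1$ and conjectured that finite-time blow-up does not occur. Their finite-time example [SWZ2] concerns a different flow, in which the extension solves the heat equation. The existence of finite-time singularities is still described as open in September and December 2026 [KMS, NA]. To my knowledge, no example was known for any target.

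### New results

We say that a closed surface $N\subset\mathbb C\times\mathbb R$ has a *waist* if it contains a band $\{(\rho(\chi)e^{i\theta},z(\chi))\}$, where $\gamma=(\rho,z)$ is a smooth unit-speed curve defined near $\chi=0$ with
$$\gamma(0)=(1,0),\qquad \rho'(0)=0,\qquad \kappa:=\rho''(0)>0 .$$
Equation (1.1) is invariant under similarities of the target. Up to similarity, every round torus has a waist, and so do dumbbell-shaped spheres.

**Theorem 1.** *Suppose $N$ has a waist. There is a nonempty set of smooth data, open in the $H^1$ topology, whose solutions blow up at a finite time $T$ as follows. Put*
$$\lambda_*(t)=C_\kappa\,(T-t)\,e^{-2\sqrt{|\log(T-t)|}},\qquad C_\kappa=\frac12\exp\Big(\frac1{2\kappa}-2-\sum_{n\ge1}\frac{\kappa}{n(n+\kappa)}\Big).$$
*There are $\xi_*,\theta_*$ such that, as $t\uparrow T$:*

*(a) $u(\xi_*+\lambda_*(t)s,t)\to\big(e^{i\theta_*}\frac{s-i}{s+i},0\big)$ in $H^1_{\rm loc}(\mathbb R)$;*

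*(b) $\lambda_*(t)\|u_x(t)\|_{L^2}^2\to2\pi$;*

*(c) $u(t)$ converges in $L^2$ to a map that is not Hölder continuous at $\xi_*$.*

No symmetry is imposed on the data. The second theorem imposes none on the target.

**Theorem 2.** *Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain that is not simply connected and has connected boundary $N$. For every $T_0>0$ there is a nonempty $H^1$-open set of smooth data whose solutions blow up before time $T_0$. In particular, this holds for every closed connected surface of positive genus in $\mathbb R^3$.*

Thus the conjecture of [SWZ1] does not extend to general targets. We do not decide it for the target $\mathbb S^1$, the case studied there.

### Method and credit

Theorem 1 uses the inner–outer scheme of [SWZ1] (see also [DdPW]). The inner problem is governed by the linearization at a bubble. Its scaling and translation modes lie in $L^2$, and testing against them gives the motion of the bubble. The outer problem is a half heat equation.

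In [SWZ1] the outer field is regular, which gives $\lambda_t\sim-\lambda$ for the scale $\lambda$. Here the bubble is pinned at the waist, so the transverse outer field has a logarithmic singularity $2a\log|x-\xi|$. This gives $\lambda_t\sim-a^2$, and the outer equation shows that $a$ varies slowly. We run the scheme as an a priori estimate rather than as a fixed point argument, which also gives stability.

The combination of modulation with a higher-order energy follows Raphaël–Schweyer [RS], who obtain a rate of similar form for the Keller–Segel system. For the harmonic map flow, singularities driven by a neck appear in Topping [T]. Theorem 2 adapts the idea of Qing–Tian [QT] and Chen–Li [CL] of forcing blow-up through a no-neck property.

## 2. Preliminaries

Write $\|\cdot\|_p$ for the norm of $L^p(\mathbb T,dx)$, and $\|\cdot\|=\|\cdot\|_2$. For a function $f$ put $\tilde f=f(\tilde x)$ and $\delta f=f(x)-f(\tilde x)$. Let
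$$K=\frac1{\pi|e^{ix}-e^{i\tilde x}|^2},\qquad d\mu=K\,dx\,d\tilde x,\qquad \Gamma(f)=\int K|\delta f|^2d\tilde x .$$
Then $\Lambda f=\int K\,\delta f\,d\tilde x$, with principal values understood, and $[f]^2:=\int f\Lambda f=\frac12\int\Gamma(f)$. The Hardy and Sobolev inequalities give
$$\|\Gamma(f)\|_\infty\lesssim\|f_x\|^2,\qquad \|\delta f\|_{L^3(\mu)}\lesssim[f],\qquad \|f\|_4^2\lesssim\|f\|(\|f\|+[f]). \tag{2.1}$$
For $0<h\le1$, the harmonic extension $f^{\rm e}(\cdot,h)=e^{-h\Lambda}f$ satisfies
$$|f^{\rm e}|\lesssim h^{-1/2}\|f\|,\qquad |\nabla f^{\rm e}|\lesssim h^{-1/2}\|f_x\|. \tag{2.2}$$

### Bubbles

For $0<\lambda\le1$ and $\xi\in\mathbb T$, put $b=e^{-\lambda}$, $w=\lambda+|x-\xi|$, and
$$\omega=e^{i\Theta}=\frac{b-e^{i(x-\xi)}}{1-be^{i(x-\xi)}},\qquad P=\Theta_x=P_\lambda(x-\xi),\qquad P_\lambda(x)=\frac{\sinh\lambda}{\cosh\lambda-\cos x}.$$
We often use the variable $y=\Theta(x)$. This Möbius change of variable preserves $\mu$ and $[\,\cdot\,]$, and
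$$P\approx\lambda/w^2,\qquad K|\delta\omega|^2=P\tilde P/\pi,\qquad \Lambda=P\Lambda_y,\qquad 1/P=P_\lambda(y).$$
In particular $\Lambda\omega=P\omega$. Equivalently, $\int K\sin\delta\Theta\,d\tilde x=0$ and $\int K(1-\cos\delta\Theta)\,d\tilde x=P$. Also $E(\omega)=\pi$.

Set $\langle f\rangle=\frac1{2\pi}\int fP=f^{\rm e}(\xi,\lambda)$ and $\|f\|_P^2=\int f^2P$. By Hardy's inequality,
$$\|f-\langle f\rangle\|_P\le\|f-f(\xi)\|_P\lesssim\lambda^{1/2}\|f_x\|. \tag{2.3}$$
The scaling and translation modes are
$$Z_1=\sin\Theta=\sinh\lambda\;\partial_\lambda\Theta,\qquad Z_2=\cosh\lambda-\cos\Theta=-\sinh\lambda\;\partial_\xi\Theta .$$
They are orthogonal in $L^2(dx)$, and
$$|Z_j|\lesssim\lambda/w,\qquad \|Z_j\|_{4/3}\lesssim\lambda^{3/4},\qquad \|Z_j\|^2=2\pi\sinh\lambda\,(1+O(\lambda)). \tag{2.4}$$

### Linearized operators

Define
$$\mathcal Lf=\int K\cos\delta\Theta\;\delta f\,d\tilde x=\Lambda f-P(f-\langle f\rangle),\qquad \mathcal M=\Lambda+\kappa P .$$
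On $e^{iny}$, the operators $P^{-1}\mathcal L$ and $P^{-1}\mathcal M$ act as $(|n|-1)_+$ and $|n|+\kappa$. Hence $\mathcal LZ_j=0$, and
$$\int f\mathcal Lf\ge\tfrac12[f]^2\qquad\text{for real } f \text{ with } \int f\omega P=0. \tag{2.5}$$

**Lemma 2.1.** *Let $f$ be real. If $\int f\omega P=0$, then $\|f_x\|\lesssim\|\mathcal Lf\|$. If $\langle f\rangle=0$, then $\|f_x\|\lesssim\|\mathcal Mf\|$.*

*Proof.* Let $g=\mathcal Lf$ or $g=\mathcal Mf$ respectively. Then $\int g=0$, so $g=F_x$ with $F$ periodic, and $F_y=g/P$. Comparing Fourier coefficients in $y$ and using (2.3),
$$\|f-\langle f\rangle\|_P\le2\|F-\langle F\rangle\|_P\lesssim\lambda^{1/2}\|g\|.$$
Since $P\lesssim1/\lambda$, we obtain $\|f_x\|=\|\Lambda f\|\lesssim\|g\|+\|P(f-\langle f\rangle)\|\lesssim\|g\|$. ∎

### The transverse profile

Let
$$\Phi=\sum_{n\in\mathbb Z}\frac{b^{|n|}e^{in\Theta}}{|n|+\kappa},\qquad c_\kappa=\frac1{2\kappa}-\log2-\sum_{n\ge1}\frac\kappa{n(n+\kappa)} .$$
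Then $\mathcal M\Phi=P\,P_\lambda(y)=1$ and $\langle\Phi\rangle=1/\kappa$. The coefficients also give $\|\Phi^2\|_P\lesssim1$ (Hausdorff–Young) and $\|\Phi\|_\infty+[\Phi]^2\lesssim\log(2/\lambda)$.

**Lemma 2.2.** *For $0\le h\le1$ we have $|\nabla\Phi^{\rm e}|\lesssim1/(w+h)$. Moreover $\Gamma(\Phi)\lesssim1/w$. If $|x-\xi|\le4\lambda$ and $2\lambda\le h\le1$, then*
$$\Phi^{\rm e}(x,h)=2\log(h/\lambda)+2c_\kappa+O\big(h+(\lambda/h)^{1/2}\big).$$

*Proof.* We have
$$\Phi^{\rm e}=\frac1\kappa+2\,{\rm Re}\sum_{n\ge1}\frac{\zeta^n}{n+\kappa},\qquad 1-\zeta=\frac{1-b^2}{1-be^{-h+i(x-\xi)}} .$$
Summation by parts gives $|\sum\frac n{n+\kappa}\zeta^{n-1}|\lesssim|1-\zeta|^{-1}$. Hence $|\nabla\Phi^{\rm e}|\lesssim|\nabla\log(1-\zeta)|\lesssim1/(w+h)$.

As $\Phi$ is even about $\xi$, it follows that $|\delta\Phi|\lesssim|\log(w/\tilde w)|$. Together with $K\lesssim|w-\tilde w|^{-2}$, this gives $\Gamma(\Phi)\lesssim1/w$.

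At $x=\xi$ we have $1-\zeta=\frac{2\lambda}h(1+O(h+\lambda/h))$, and
$$\sum_{n\ge1}\frac{\zeta^n}{n+\kappa}=-\log(1-\zeta)-\sum_{n\ge1}\frac{\kappa}{n(n+\kappa)}+O(|1-\zeta|^{1/2}).$$
Moving $x$ by at most $4\lambda$ changes $\Phi^{\rm e}$ by $O(\lambda/h)$. ∎

## 3. The inner problem

In Sections 3–5, $N$ has a waist. For a map $u=(\rho(\chi)e^{i\theta},z(\chi))$ into the band, write $\rho=\rho(\chi)$ and $\gamma=\gamma(\chi)$. Then
$$E=\frac14\iint|\delta\gamma|^2d\mu+\frac12\iint\rho\tilde\rho\,(1-\cos\delta\theta)\,d\mu . \tag{3.1}$$
Since $\gamma$ has unit speed, $|\delta\gamma|^2-(\delta\chi)^2$ equals $(\delta\chi)^4$ times a smooth function of $(\chi,\tilde\chi)$, and $\gamma'(\chi)\cdot\delta\gamma=\delta\chi+O(|\delta\chi|^3)$. The flow is $\theta_t=\alpha$, $\chi_t=\beta$, where
$$\begin{aligned}
\alpha&=-\int K\sin\delta\theta\,d\tilde x+\frac1\rho\int K\,\delta\rho\,\sin\delta\theta\,d\tilde x,\\
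\beta&=-\int K\,\gamma'(\chi)\cdot\delta\gamma\,d\tilde x-\rho'(\chi)J,\qquad J=\int K\tilde\rho\,(1-\cos\delta\theta)\,d\tilde x\ge0 .
\end{aligned}\tag{3.2}$$

We will fix a large constant $B$, and then a small $\varepsilon$ depending on $B$. The constants in $\lesssim$, $O$, $c$, $C$, $C_i$ depend only on $N$. Those in $\lesssim_B$ and $O_B$ may also depend on $B$.

We consider maps with $\theta=\Theta+\varphi$, where $\varphi$ is periodic and
$$\int\varphi\,\omega P=0,\qquad [\varphi]+[\chi]+\|\chi\|_\infty\le\varepsilon,\qquad a:=\kappa\langle\chi\rangle>0,\qquad \lambda\le8a^2 . \tag{3.3}$$
Write $\chi=a\Phi+\eta$, so that $\langle\eta\rangle=0$. Put
$$X^2=\|\tau(u)\|^2=\int(\rho^2\alpha^2+\beta^2),\qquad D=\lambda^{1/2}X,\qquad r=\lambda^{1/2}(\|\varphi_x\|+\|\eta_x\|).$$

By Taylor's formula and (2.1), $E(e^{i\theta})=\pi+\frac12\int\varphi\mathcal L\varphi+O([\varphi]^3)$. Since $1\le\rho\le1+C\chi^2$, (3.1) and (2.5) give
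$$[\varphi]^2+[\chi]^2\lesssim E(u)-\pi\lesssim[\varphi]^2+[\chi]^2+\|\chi\|_\infty^2 . \tag{3.4}$$

**Lemma 3.1.** *Under (3.3), $r\lesssim D+a^2$. If $r=0$, then $D\le C_0a^2$.*

*Proof.* By (2.3), $\|\eta\|_P+\|\varphi-\langle\varphi\rangle\|_P\lesssim r$. Pointwise we have $\chi^2\lesssim a^2\Phi^2+\varepsilon|\eta|$ and $|\rho_x|\lesssim\varepsilon|\eta_x|+a|\chi|/w$. As $a\lesssim\varepsilon$, it follows that
$$\|\chi\|_P\lesssim a+r,\qquad \|\chi^2\|_P+\lambda^{1/2}\|\rho_x\|\lesssim a^2+\varepsilon r . \tag{3.5}$$
Let $G=\Gamma(\varphi)+\Gamma(\chi)$. By (2.1) and Lemma 2.2,
$$G\lesssim a^2/w+r^2/\lambda,\qquad \int G\lesssim\varepsilon^2 . \tag{3.6}$$
Thus $G\lesssim a^2/w+\min(G,r^2/\lambda)$. Interpolating the last term between $L^1$ and $L^\infty$ gives
$$\|G\|_p\lesssim\lambda^{1/p-1}\big(a^2+\varepsilon^{2/p}r^{2-2/p}\big),\qquad p=2,4 . \tag{3.7}$$
The same bound holds for $\Gamma(\varphi)$ without the term $a^2$.

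Expand (3.2) in $\delta\varphi$, and use $|\sin\delta\Theta|\le|\delta\omega|$, $\Gamma(\omega)=2P$ and Cauchy–Schwarz. This gives
$$|J-P|\lesssim P\|\chi\|_P^2+P^{1/2}\Gamma(\varphi)^{1/2}+\Gamma(\varphi),$$
and, for $R_1:=\alpha+\mathcal L\varphi$ and $R_2:=\beta+\mathcal M\chi$,
$$|R_1|\lesssim G+P^{1/2}\|\rho_x\|,\qquad |R_2|\lesssim G+P\chi^2+P\|\chi\|_P^2 . \tag{3.8}$$
By (3.5) and (3.7), $\lambda^{1/2}(\|R_1\|+\|R_2\|)\lesssim a^2+\varepsilon r$.

Now $\mathcal L\varphi=R_1-\alpha$ and $\mathcal M\eta=R_2-\beta-a$, while $\lambda^{1/2}a\lesssim a^2$. Lemma 2.1 gives $r\lesssim D+a^2+\varepsilon r$, and we absorb the last term. If $r=0$, the same identities give $D\lesssim a^2$. ∎

From now on we also assume
$$D\le8Ba^2,\qquad\text{so that}\qquad r\lesssim Ba^2 . \tag{3.9}$$
Since $\eta^{\rm e}(\xi,\lambda)=0$, Lemma 2.2 and (2.2) give, for $|x-\xi|\le4\lambda$ and $2\lambda\le h\le1$,
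$$\chi^{\rm e}(x,h)=2a\Big(\log\frac h\lambda+c_\kappa+O\big(h+(\lambda/h)^{1/2}\big)\Big)+O_B\big(a^2(h/\lambda)^{1/2}\big). \tag{3.10}$$

The next lemma computes the force on the bubble.

**Lemma 3.2.** *Under (3.3) and (3.9),*
$$\int\alpha Z_1=-2\pi a^2+O_B(a^{5/2}),\qquad \int\alpha Z_2=O_B(a^{5/2}).$$

*Proof.* The first term of $\alpha$ in (3.2) equals $-\mathcal L\varphi+O(\Gamma(\varphi))$. Since $\mathcal LZ_j=0$, it contributes $O(\|Z_j\|_{4/3}\|\Gamma(\varphi)\|_4)=O(r^{3/2})$.

In the second term, replace $\sin\delta\theta$ by $\sin\delta\Theta$. By (2.4) and (3.7), the error is at most
$$C\int|Z_j|\,G^{1/2}\Gamma(\varphi)^{1/2}\lesssim(a^2+r^{3/2})^{1/2}r^{3/4}\lesssim_Ba^{5/2}.$$
Let $\mathcal H$ be the Hilbert transform in $y$, with kernel $\frac1{2\pi}\cot\frac{y-\tilde y}2$. Then $\int K\delta\rho\sin\delta\Theta\,d\tilde x=-P\,\mathcal H(\rho-1)$. Replacing $1/\rho$ by $1$ costs $O(\|\rho-1\|_P^2)=O_B(a^4)$. Therefore
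$$\int\alpha Z_j\,dx=\int(\rho-1)\,\mathcal HZ_j\,dy+O_B(a^{5/2}),\qquad \mathcal HZ_1=-\cos y,\quad \mathcal HZ_2=-\sin y .$$
By (3.5), $\rho-1=\frac\kappa2a^2\Phi^2+O_B(a^3)$ in $L^1(dy)$. Finally, $\Phi$ is even in $y$, and
$$\int\Phi^2\cos y\,dy=4\pi\sum_{n\ge0}\frac{b^{2n+1}}{(n+\kappa)(n+1+\kappa)}=\frac{4\pi}\kappa+O(\lambda^{1/2}).\qquad∎$$

Decompose $\alpha=A_1Z_1+A_2Z_2+\alpha^\perp$ with $\int\alpha^\perp\omega P=0$. Put $A=|A_1|+|A_2|$ and $Y=\lambda[\alpha^\perp]$. Since $A\lesssim\|\alpha\|_P\lesssim\lambda^{-1/2}X$, we have $\lambda A\lesssim D$ and $\|\alpha^\perp\|\lesssim X$.

**Lemma 3.3.** *Under (3.3) and (3.9), the condition $\int\varphi\omega P=0$ determines $(\lambda,\xi)$ locally as a smooth function of $\theta\in H^1$. Along the flow, $|\lambda_t|+|\xi_t|\lesssim D$, and*
$$|\lambda_t+a^2|+|\xi_t|\lesssim_Ba^{5/2}+aY^{1/2}, \tag{3.11}$$
$$\lambda^2(X^2)_t+cY^2\le C_1Ba^6 . \tag{3.12}$$

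It is essential that the right side of (3.12) is only linear in $B$.

*Proof.* **Modulation.** A variation of $(\lambda,\xi)$ gives $\dot\Theta=A_1'Z_1+A_2'Z_2$, where $(A_1',A_2')=(\dot\lambda,-\dot\xi)/\sinh\lambda$. The variation of $\omega P$ is $(\dot\Theta\omega)_x$. So the variation of $\int\varphi\omega P$ is
$$\int\dot\theta\,\omega P-\int\dot\Theta\,\omega P-\int\varphi_x\dot\Theta\,\omega=\int\dot\theta\,\omega P-\pi(iA_1'-A_2')+O\big(r(|A_1'|+|A_2'|)\big).$$
As $r$ is small, the implicit function theorem applies. Taking $\dot\theta=\alpha$ gives $A_j'=A_j+O(rA)$, and hence $|\lambda_t|+|\xi_t|\lesssim D$.

By (2.1), (2.4) and $\lambda X\lesssim_Ba^3$,
$$\Big|\int\alpha^\perp Z_j\Big|^2\lesssim\lambda^{3/2}X(X+[\alpha^\perp])=D(\lambda X+Y)\lesssim_Ba^5+a^2Y .$$
Since $A_j\|Z_j\|^2=\int\alpha Z_j-\int\alpha^\perp Z_j$, Lemma 3.2 yields (3.11). It also yields
$$\lambda^2A^2\le Ca^4+O_B(a^5+a^2Y). \tag{3.13}$$

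**Dissipation.** Differentiating the gradient flow equations in time gives
$$\tfrac12(X^2)_t=-E''-\int\rho\rho'\beta\alpha^2,\qquad E''=\partial_s^2E(\theta+s\alpha,\chi+s\beta)\big|_{s=0}.$$
The first term of (3.1) contributes $[\beta]^2+O(\int G\beta^2)$ to $E''$. The second contributes $\frac12\iint I\,d\mu$, where
$$I=\rho\tilde\rho\cos\delta\theta\,(\delta\alpha)^2+2\,\partial_s(\rho\tilde\rho)\sin\delta\theta\;\delta\alpha+\partial_s^2(\rho\tilde\rho)(1-\cos\delta\theta).$$
Here $\partial_s^2(\rho\tilde\rho)\ge\frac\kappa2(\beta^2+\tilde\beta^2)$ and $|\partial_s(\rho\tilde\rho)|\lesssim|\chi\beta|+|\tilde\chi\tilde\beta|$. Using $\sin^2\le2(1-\cos)$ and completing the square,
$$I\ge\big(\cos\delta\Theta-C(\chi^2+\tilde\chi^2+|\delta\varphi|)\big)(\delta\alpha)^2 .$$
Since $|\delta\alpha|\le A|\delta\omega|+|\delta\alpha^\perp|$, the $L^3(\mu)$ bound in (2.1) gives
$$\iint(\chi^2+\tilde\chi^2+|\delta\varphi|)(\delta\alpha)^2d\mu\lesssim\varepsilon[\alpha^\perp]^2+A^2(\|\chi\|_P^2+r).$$
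Also $\int|\beta|\alpha^2\lesssim DA^2+X\|\alpha^\perp\|_4^2$. With (2.5) we obtain
$$\tfrac12(X^2)_t+[\beta]^2+\tfrac14[\alpha^\perp]^2\le C\big(Ba^2A^2+\|G\|\,\|\beta\|_4^2+X\|\alpha^\perp\|_4^2\big).$$
Multiply by $\lambda^2$, and use (3.13), (2.1) and $\|G\|+X\lesssim_B\lambda^{-1/2}a^2$. The right side is then at most
$$CBa^6+O_B\big(a^7+a^4Y+a^4\lambda[\beta]\big).$$
Young's inequality gives (3.12) once $\varepsilon$ is small in terms of $B$. ∎

## 4. Blow-up in finite time

Call a smooth map *admissible* if it satisfies (3.3) for some $(\lambda,\xi)$, and
$$E<\pi+\varepsilon^4,\qquad \|\chi\|_\infty<\varepsilon^2,\qquad [\varphi]+[\chi]<\varepsilon/2,\qquad \lambda<a^2,\qquad D<Ba^2 .$$
By Lemma 3.3, admissibility is an $H^1$-open condition. Admissible maps exist if $B>C_0$: take $\varphi=\eta=0$ and $\lambda=a^3$ with $a$ small, and use (3.4) and Lemma 3.1. The admissible maps are the data of Theorem 1.

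**Proposition 4.1.** *Let $B$ be large and $\varepsilon$ small. Suppose $u(t_0)$ is admissible, with parameters $\lambda_0,\xi_0,a_0$. Put $L_0=\lambda_0/a_0^2$, $t_1=t_0+L_0/2$ and $\nu=1/\log(1/a_0)$. Then the solution is smooth on $[t_0,t_1]$ and satisfies (3.3) and (3.9) there. Moreover, $u(t_1)$ is admissible, and on $[t_0,t_1]$*
$$a=a_0(1+O_B(\nu)),\qquad \lambda=\lambda_0-a_0^2(t-t_0)+O_B(\nu\lambda_0),\qquad |\xi-\xi_0|\lesssim_Ba_0^{1/2}\lambda_0 . \tag{4.1}$$

*Proof.* Consider the maximal subinterval of $[t_0,t_1]$, starting at $t_0$, on which the solution and its parameters exist and satisfy
$$[\varphi]+[\chi]+\|\chi\|_\infty\le\varepsilon,\quad |a-a_0|\le\frac{a_0}2,\quad \frac{\lambda_0}4\le\lambda\le2\lambda_0,\quad |\xi-\xi_0|\le\lambda_0,\quad X^2\le\frac{2B^2a_0^4}{\lambda_0}.$$
These bounds imply (3.3) and (3.9). They also bound $\|u_x\|$, $\lambda_t$ and $\xi_t$, so the solution and the parameters extend past the endpoint. It therefore suffices to improve each bound.

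*Smallness.* By (3.2), $\beta\le0$ at a positive maximum of $\chi$, and $\beta\ge0$ at a negative minimum. Thus $\|\chi\|_\infty$ does not increase. Neither does $E$, so (3.4) gives $[\varphi]+[\chi]\lesssim\varepsilon^2$.

*The bound on $X$.* Integrating (3.12),
$$X^2(t)+c\int_{t_0}^t\frac{Y^2}{\lambda^2}\le(B^2+C_2B)\frac{a_0^4}{\lambda_0}.$$
Fix $B>\max(1,C_0,2C_2)$. Then $X^2\le\frac32B^2a_0^4/\lambda_0$ and $\int Y^2dt\lesssim_B\lambda_0a_0^4$.

*The bound on $a$.* By (2.2), the quantity $\chi^{\rm e}(\xi_0,L_0)$ changes by at most $CL_0^{-1/2}\int X\,dt\lesssim_Ba_0$. By (3.10), it equals $4a(t)\log(1/a_0)+O_B(a_0)$. Hence $a=a_0(1+O_B(\nu))$.

*The bounds on $\lambda$ and $\xi$.* Hölder's inequality gives
$$\int aY^{1/2}dt\lesssim_Ba_0(\lambda_0a_0^4)^{1/4}L_0^{3/4}=a_0^{1/2}\lambda_0 .$$
Integrating (3.11) now gives the rest of (4.1).

All the bounds have been improved, so they hold on $[t_0,t_1]$. At $t_1$ we have $\lambda=(\frac12+O_B(\nu))\lambda_0<a^2$ and
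$$D^2\le\big(\tfrac34+O_B(\nu)\big)B^2a_0^4<B^2a^4 .$$
So $u(t_1)$ is admissible. ∎

Iterating from admissible data gives times $t_k$, with parameters $\lambda_k,a_k$ and $L_k=\lambda_k/a_k^2$, such that $t_{k+1}-t_k=L_k/2$. The ratios $\lambda_{k+1}/\lambda_k$ and $L_{k+1}/L_k$ are close to $\frac12$. Hence $t_k\uparrow T<\infty$ and $\lambda(t)\to0$.

Since $\|P\|^2=2\pi\coth\lambda$, (3.5), (3.9) and Lemma 2.2 give
$$\lambda\|u_x\|^2=2\pi+O_B(a). \tag{4.2}$$
**Thus the solution blows up at the finite time $T$.**

## 5. The outer problem and the rate

In this section constants may depend on $B$, and $o(1)$ refers to $t\uparrow T$. Put
$$L=T-t,\qquad \sigma=-\log L,\qquad \ell=\log(L/\lambda).$$
Summing (4.1) shows that $\xi(t)$ has a limit $\xi_*$. Together with (3.9), it gives
$$\lambda\approx a^2L,\qquad |\xi-\xi_*|\lesssim a^{1/2}\lambda,\qquad X+\|\varphi_x\|+\|\eta_x\|\lesssim aL^{-1/2}. \tag{5.1}$$

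**Step 1: the outer equation.** We have $\chi_t+\Lambda\chi=-\kappa P\chi+R_2$. At scale $L$ the right side acts as a point source.

To see this, fix $M\ge1$ and let $L/M\le h\le L$. Let $\psi$ be either $\frac1{2\pi}P_h(\cdot-\xi_*)$ or $h\partial_h$ of this function. Then $\|\psi\|_p\lesssim_ML^{1/p-1}$ and $\|\psi_x\|\lesssim_ML^{-3/2}$. By (2.3), (3.5) and (5.1),
$$\kappa\int P\chi\psi=2\pi a\,\psi(\xi_*)+O(a\lambda^{1/2}\|\psi_x\|)=2\pi a\,\psi(\xi_*)+O_M(a^2/L).$$
By (3.6) and (3.8),
$$\int|R_2\psi|\lesssim a^2\|1/w\|_{4/3}\|\psi\|_4+\frac{a^4}\lambda\|\psi\|_1+a^2\|\psi\|_\infty\lesssim_M\frac{a^{3/2}}L .$$
Put $W(t,h)=\chi(t)^{\rm e}(\xi_*,h)$. Since $P_h(0)=\coth(h/2)$, we obtain, for $L/M\le h\le L$,
$$W_t-W_h=-\frac{2a}h\big(1+O_M(a^{1/2}+L^2)\big),\qquad (W_t-W_h)_h=\frac{2a}{h^2}\big(1+O_M(a^{1/2}+L^2)\big). \tag{5.2}$$
In particular, $p=W(t,T-t)$ satisfies
$$p_\sigma=-2a\big(1+O(a^{1/2}+L^2)\big). \tag{5.3}$$

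**Step 2: $a$ tends to zero slowly.** For $t$ near $T$, (5.3) gives $p_\sigma\le-a$. As $p$ is bounded, $\int^\infty a\,d\sigma<\infty$. Each interval $[t_k,t_{k+1}]$ has $\sigma$-length comparable to $1$, and $a\approx a_k$ on it. So $a\to0$.

Hence the relative errors in (4.1) tend to zero. This gives $a_{k+1}/a_k\to1$, $L_{k+1}/L_k\to\frac12$ and $T-t_k=L_k(1+o(1))$. Consequently
$$\lambda=a^2L(1+o(1)),\qquad \ell\to\infty,\qquad \ell=o(\sigma). \tag{5.4}$$
Moreover, for fixed $M$, $a(t')/a(t)\to1$ uniformly for $t'\in[t-ML,t]$.

**Step 3: matching.** We claim that
$$p=2a(\ell+c_\kappa+o(1)). \tag{5.5}$$
Lemma 2.2, (2.2) and (5.1) give $|W_h(t',h')|\lesssim a(t')/h'$ whenever $h'\le T-t'$.

Let $L/M\le h\le L$. Integrate the second equation of (5.2) along the line $t'\mapsto(t',h+t-t')$, for $t-ML\le t'\le t$. On this line the height lies between $(T-t')/M$ and $T-t'$, so (5.2) applies. We get
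$$\begin{aligned}W_h(t,h)&=W_h(t-ML,h+ML)+2a\Big(\frac1h-\frac1{h+ML}\Big)+o\Big(\frac aL\Big)\\&=\frac{2a}h+O\Big(\frac a{ML}\Big)+o\Big(\frac aL\Big),\end{aligned}$$
where the constant in $O$ does not depend on $M$. On the other hand, (3.10) gives
$$W(t,L/M)=2a\big(\ell-\log M+c_\kappa+o(1)\big)+O(aM^{-1/2}).$$
Integrating $W_h$ from $L/M$ to $L$ yields $\limsup_{t\uparrow T}|p/(2a)-\ell-c_\kappa|\lesssim M^{-1/2}$. Letting $M\to\infty$ proves (5.5).

**Step 4: the rate.** By (5.4) and (5.5), $p=2\ell e^{-\ell/2}(1+o(1))$. For $t$ near $T$, define $\hat\ell>2$ by $p=2\hat\ell e^{-\hat\ell/2}$. Then $\hat\ell=\ell+o(1)$.

By (5.4), the relative error in (5.3) is $o(1/\ell)$. Therefore
$$\Big(\frac12-\frac1{\hat\ell}\Big)\hat\ell_\sigma=-\frac{p_\sigma}p=\frac1{\hat\ell+c_\kappa+o(1)},\qquad\text{that is,}\qquad \big(\hat\ell+c_\kappa-2+o(1)\big)\hat\ell_\sigma=2 .$$
Integration gives $(\hat\ell+c_\kappa-2)^2=4\sigma+o(\hat\ell)$. Hence $\ell=2\sqrt\sigma+2-c_\kappa+o(1)$. Since $C_\kappa=e^{c_\kappa-2}$,
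$$\lambda=Le^{-\ell}=\lambda_*(t)(1+o(1)).$$
With (4.2), this proves (b).

**Step 5: the profile and the limit map.** Lemma 3.3 gives $\|\varphi_t\|\le\|\alpha\|+\|\Theta_t\|\lesssim X$. By (2.2) and (5.1), the quantity $\varphi(t)^{\rm e}(\xi_*,L)$ has $\sigma$-derivative $O(a)$, and it differs from $\langle\varphi\rangle$ by $O(a)$. Since $a$ is integrable in $\sigma$, $\langle\varphi\rangle$ converges to some $\theta_*$.

In the variable $s=(x-\xi_*)/\lambda_*$, both $\varphi-\langle\varphi\rangle$ and $\chi$ tend to $0$ in $H^1_{\rm loc}$, because $a+r\to0$. Also $\omega\to\frac{s-i}{s+i}$, because $\xi-\xi_*=o(\lambda)$. This proves (a).

Finally, $\int_t^TX\lesssim aL^{1/2}$. So $u(t)$ converges in $L^2$, and by (2.2)
$$\chi(T)^{\rm e}(\xi_*,L)=p+O(a)=\big(4\sqrt{C_\kappa}+o(1)\big)\sqrt\sigma\,e^{-\sqrt\sigma}.$$
This tends to $0$ more slowly than any power of $L$, which is impossible if $\chi(T)$ is Hölder continuous at $\xi_*$. This proves (c) and completes the proof of Theorem 1. ∎

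## 6. Proof of Theorem 2

Call a loop in $N$ *essential* if it is not contractible in $\overline\Omega$. Essential loops exist: otherwise van Kampen's theorem would make $\pi_1(\overline\Omega)$ a quotient of $\pi_1(\mathbb R^n)=1$. For a surface in $\mathbb R^3$, the rank of $H_1(\Omega)$ equals the genus, so the last sentence of the theorem follows from the rest.

Let $m$ be the infimum of $E$ over smooth essential loops. Let $q\in N$ be a point farthest from the origin.

**Lemma 6.1.** *No smooth essential loop of energy $m$ passes through $q$.*

*Proof.* Suppose $v$ is such a loop. Let $V$ be its harmonic extension to the unit disc, and assume $V(1)=q$. Let $d$ be the signed distance to $N$, positive outside $\Omega$.

The harmonic function $q\cdot V$ is nonconstant and is maximal at $1$. Hopf's lemma shows that $d\circ V$ has positive radial derivative at $1$. Since $d\circ V=0$ on the unit circle, $d\circ V\le0$ on a connected neighbourhood $\mathcal U$ of $1$ in the closed disc. Let $e_0>0$ be the energy of $V$ in $\mathcal U$.

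Let $s>0$ be a small regular value of $d\circ V$. The outermost curves of $\{d\circ V=s\}$ bound finitely many disjoint smooth discs $\Delta_j$ in the interior. None of them meets $\mathcal U$. Outside these discs, $V$ takes values in $\{d\le s\}$, which retracts onto $\overline\Omega$. Since $v$ is essential, some loop $\Pi\circ V|_{\partial\Delta_j}$ is essential.

On $\{d=s\}$ we have $\Pi={\rm id}-s\nabla d$, and this map extends to $\mathbb R^n$ with Lipschitz constant $1+O(s)$. Parametrizing $\Delta_j$ conformally, we obtain $m\le(1+O(s))(m-e_0)$. This is false for small $s$. ∎

**Lemma 6.2.** *There is $\varepsilon_1>0$ with the following property. Let $u:\mathbb T\to N$ be smooth with $E(u)\le m+1$. Let $I$ be an interval of length $l\le1$ such that $\|\tau(u)\|_{L^2(I)}\le1$ and $\int_I\Gamma(u)\le\varepsilon_1$. Then $\|u_x\|_{L^2(\frac12I)}\lesssim l^{-1/2}$.*

*Proof.* The component of $\delta u$ normal to $N$ at $u(x)$ is $O(|\delta u|^2)$. Hence
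$$|\Lambda u|\le|\tau(u)|+C\,\Gamma(u). \tag{6.1}$$
Let $g$ be a cutoff supported in $I$ and equal to $1$ on $\frac12I$, with $\|g_x\|\lesssim l^{-1/2}$. By (2.1),
$$g^2\Gamma(u)\lesssim\Gamma(gu)+\Gamma(g)\lesssim\|(gu)_x\|^2+1/l .$$
Thus $\|g\Gamma(u)\|^2\lesssim\varepsilon_1(\|(gu)_x\|^2+1/l)$. The identity $\Lambda(gu)=g\Lambda u+u\Lambda g-\int K\,\delta g\,\delta u\,d\tilde x$ now gives
$$\|(gu)_x\|\lesssim l^{-1/2}+\varepsilon_1^{1/2}\|(gu)_x\| ,$$
and we absorb the last term. ∎

**Lemma 6.3.** *There is $\varepsilon_2>0$ such that $\|\tau(u)\|>1$ for every smooth essential loop $u$ with $E(u)\le m+\varepsilon_2$ and $\|u-q\|\le\varepsilon_2$.*

*Proof.* Suppose instead that there are essential loops $u_k$ with $E(u_k)\to m$, $u_k\to q$ in $L^2$ and $\|\tau(u_k)\|\le1$. We pass to subsequences freely.

**Step 1: a bubble.** Since $u_k$ is not contractible in $N$, its harmonic extension leaves a fixed tubular neighbourhood of $N$ at some point $(\xi_k,\lambda_k)$. Since $u_k\to q$, we have $\lambda_k\to0$. Write $u_k=v_k\circ\Theta_k$, where $\Theta_k$ has parameters $(\lambda_k,\xi_k)$. Then $v_k\rightharpoonup v$ in $H^{1/2}$. The limit $v$ is nonconstant, because its mean does not lie on $N$.

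We have $\int|\tau(v_k)|^2/P_{\lambda_k}(y)\,dy\le1$, so $\tau(v_k)\to0$ in $L^2_{\rm loc}(\mathbb T\setminus\{0\})$. By Lemma 6.2, $v_k$ is bounded in $H^1_{\rm loc}(\mathbb T\setminus S)$ for a finite set $S\ni0$. Off $S$, therefore, $v_k\to v$ locally uniformly and $\Lambda v_k\rightharpoonup\Lambda v$ in $L^2_{\rm loc}$. So $\tau(v)=0$ there.

Points have zero $H^{1/2}$-capacity, so $v$ is weakly half-harmonic on $\mathbb T$. Weakly half-harmonic maps in $H^{1/2}(\mathbb T;N)$ are smooth [DR, DP]. Thus $v$ is smooth.

**Step 2: strong convergence.** We have $\frac14\Gamma(v_k-v)\,dy\rightharpoonup\nu$, where $\nu$ is a measure supported on $S$ and $m=E(v)+\nu(S)$. Suppose $\nu_0=\nu(\{y_0\})>0$. Then $\nu_0<m$.

Let $p_0=v(y_0)$, and let $g$ be a standard cutoff at a small scale $l$ around $y_0$. Put $g_1=g$, $g_2=1-g$, and
$$v_k^j=\Pi\big(p_0+g_j(v_k-p_0)\big),\qquad v^j=\Pi\big(p_0+g_j(v-p_0)\big).$$
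In the transition region of $g$, the maps $v_k$ are close to $p_0$, bounded in $H^1$ and uniformly convergent. Hence $v_k^j=v^j+g_j(v_k-v)+o(1)$ in $H^{1/2}$. It follows that
$$E(v_k^1)\to E(v^1)+\nu_0,\qquad E(v_k^2)\to E(v^2)+m-E(v)-\nu_0 .$$
As $l\to0$, these limits tend to $\nu_0$ and $m-\nu_0$, both less than $m$. So for small $l$ and large $k$, neither loop is essential. But $v_k$ is freely homotopic to their product, which is a contradiction.

Thus $v_k\to v$ strongly in $H^{1/2}$, and $E(v)=m$. Convergence in $H^{1/2}$ implies convergence in ${\rm BMO}\cap L^1$, which preserves the free homotopy class [BN]. So $v$ is essential.

**Step 3: no neck.** We drop the index $k$ from $u,\lambda,\xi$. By Step 2, $\Gamma(u)\lesssim P+G_k$, where $G_k\ge0$ and $\int G_k\to0$. So Lemma 6.2 applies on the interval of length $cw(x)$ around each $x$, for a small fixed $c$. Summing over dyadic values of $w$ gives $\|w^{3/4}u_x\|\lesssim1$.

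The functions $F=u^{\rm e}_x-iu^{\rm e}_h$ and $F\cdot F$ are holomorphic in $x+ih$ and vanish at $h=\infty$. On $h=0$, their imaginary parts are $\Lambda u$ and $2u_x\cdot\tau(u)$. Their real parts are therefore conjugate Poisson integrals of these boundary values. At the point $(\xi,h)$ with $h\le1$, the conjugate kernel is bounded by a multiple of
$$Q_h=\frac{|x-\xi|}{|x-\xi|^2+h^2}\lesssim h^{-7/4}w^{3/4}.$$
Using (6.1), we find at $(\xi,h)$
$$|u^{\rm e}_x|\lesssim h^{-1/2}+\int Q_h\Gamma(u),\qquad \big||u^{\rm e}_x|^2-|u^{\rm e}_h|^2\big|\lesssim h^{-7/4}.$$
Hence $|u^{\rm e}_h|\lesssim h^{-7/8}+\int Q_h\Gamma(u)$.

Fix $R>1$ and $h_0<1$. Since $\int_{R\lambda}^1Q_h\,dh\lesssim\min(1,w/(R\lambda))$,
$$|u^{\rm e}(\xi,h_0)-u^{\rm e}(\xi,R\lambda)|\lesssim h_0^{1/8}+R^{-1/2}+\int G_k .$$
As $k\to\infty$, the left side tends to $|q-V(\frac{R-1}{R+1})|$, where $V$ is the harmonic extension of $v$ to the disc. Letting $R\to\infty$ and $h_0\to0$ gives $V(1)=q$. This contradicts Lemma 6.1. ∎

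**Conclusion.** Fix $0<\epsilon<\min(T_0,\varepsilon_2/2)$. Consider the $H^1$-open set of smooth essential loops $u_0$ with
$$E(u_0)<m+\epsilon,\qquad \|u_0-q\|<\epsilon .$$

This set is nonempty. Take an essential loop $v$ with $E(v)<m+\epsilon$, and a smooth isotopy $\Psi_s$ of $N$ with $\Psi_0={\rm id}$ and $\Psi_1(v(0))=q$. Choose a smooth $g:\mathbb T\to[0,1]$ with $g(0)=1$ and $\|g\|+[g]$ small. The loop $\bar v(x)=\Psi_{g(x)}(v(x))$ is essential, and $\bar v(0)=q$. Since $|\delta(\bar v-v)|\lesssim|\delta g|+g|\delta v|$, we still have $E(\bar v)<m+\epsilon$. The loop $u_0=\bar v\circ\Theta$ has the same energy, and it tends to $q$ in $L^2$ as $\lambda\to0$.

Suppose that the solution with data in this set were smooth on $[0,\epsilon]$. It would remain essential, so $E\ge m$ and $\int_0^\epsilon\|u_t\|^2dt<\epsilon$. By Cauchy–Schwarz, $\|u(t)-q\|<2\epsilon$ throughout $[0,\epsilon]$. Also $\|\tau(u(t))\|<1$ at some time in this interval. This contradicts Lemma 6.3 and proves Theorem 2. ∎
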